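# Non-abelian Hodge theory in characteristic $p$ in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen and Zhu proved that on a curve in characteristic $p$ the stack of flat $G$-bundles is a twisted form of the stack of $G$-Higgs bundles over the Hitchin base. They asked for a higher-dimensional version. We prove one for every reductive group and every bounded family of smooth proper varieties, in all but finitely many characteristics. No nilpotence, stability or Chern class condition is imposed. The correspondence preserves slope stability, and for vector bundles it identifies de Rham and Dolbeault cohomology. Examples show that the excluded primes must depend on both the family and the group, even for varieties that lift to the Witt vectors.

## 1. Introduction

Let $X$ be a smooth proper variety of dimension $d$ over an algebraically closed field $k$ of characteristic $p$, with relative Frobenius $F:X\to X'$. Let $G$ be a split reductive group over $\mathbb Z$, with Lie algebra $\mathfrak g$. Fix homogeneous generators $c_i$ of $\mathbb Q[\mathfrak g]^G$, of degrees $e_i$ and with integer coefficients. For $\mathrm{GL}_r$ take the coefficients of the characteristic polynomial. The Hitchin base is
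$$B'=\bigoplus_i H^0(X',\mathrm{Sym}^{e_i}\Omega^1_{X'}).$$

Let $\mathrm{Higgs}_G(X')$ be the stack of all $G$-Higgs bundles $(E',\phi)$ on $X'$, and $\mathrm{Loc}_G(X)$ the stack of all flat $G$-bundles $(E,\nabla)$ on $X$. The first maps to $B'$ by the $c_i(\phi)$. The second maps to $B'$ by the $c_i(\psi)$, where $\psi$ is the $p$-curvature: these sections are horizontal, so they descend to $X'$.

### Previous results

For curves, the two stacks are isomorphic étale locally over $B'$. This is due to Bezrukavnikov–Braverman [BB] for $\mathrm{GL}_r$ over the locus of smooth spectral curves, to Groechenig [Gr] for $\mathrm{GL}_r$ over all of $B'$, and to Chen–Zhu [CZ] for reductive $G$. Chen and Zhu also identify $\mathrm{Loc}_G$ with a twist of $\mathrm{Higgs}_G$ by a torsor. Later work on curves treats semistability [dCGZ, HZ] and parabolic structures [Sh].

The higher-dimensional problem is raised in the introduction of [CZ]. The best results I know of are the following.

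* If $X$ lifts to $W_2(k)$, Ogus–Vologodsky [OV] construct a correspondence for objects that are *nilpotent* of exponent at most $p$. See also [LSZ].
* Hao [Ha] proves the full correspondence for $\mathrm{GL}_r$ on *abelian varieties*.
* For a fixed holonomic $\mathcal D$-module in characteristic zero and $p\gg0$, Bitoun [Bi] splits the Azumaya algebra $\mathcal D$ of differential operators on the *regular locus* of its $p$-support.
* S. Zhang [Zh] shows that $\mathcal D$ fails to split on some section of $T^*X'$ whenever $X$ has a non-closed global one-form. Such $X$ do not lift to $W_2(k)$.

### New results

Fix a smooth proper morphism $\mathcal X\to\mathcal M$ with geometrically connected fibres, where $\mathcal M$ is of finite type over $\mathbb Z$. For example, take a model of one complex projective manifold, or the family of all smooth subvarieties of $\mathbb P^n$ with a given Hilbert polynomial.

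In §3 we define a Picard stack $\mathscr P$ over $B'$ acting on $\mathrm{Higgs}_G(X')$, and a stack $\mathscr H$ over $B'$. They are the analogues of the stacks with these names in [CZ].

**Theorem A.** *There is $p_0=p_0(\mathcal X/\mathcal M,G)$ such that the following holds for every geometric fibre $X$ of characteristic $p>p_0$.*

1. *$\mathscr H$ is an étale locally trivial $\mathscr P$-torsor, and there is a canonical isomorphism over $B'$*
$$\mathscr H\times^{\mathscr P}\mathrm{Higgs}_G(X')\ \xrightarrow{\ \sim\ }\ \mathrm{Loc}_G(X).$$
2. *There are an étale surjection $S\to B'$ and an isomorphism over $S$*
$$\mathrm{Higgs}_G(X')\times_{B'}S\ \simeq\ \mathrm{Loc}_G(X)\times_{B'}S$$
*with the following properties. If geometric points $(E',\phi)$ and $(E,\nabla)$ correspond, then $E$ and $F^*E'$ lie in a connected family of $G$-bundles. For any polarization of $X$, one of the two objects is slope semistable, or slope stable, if and only if the other is.*

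In particular, the Hitchin and $p$-Hitchin maps have the same image and isomorphic geometric fibres, and the two stacks have the same singularities. Also, every $G$-bundle admitting a flat connection deforms to a Frobenius pullback.

For $G=\mathrm{GL}_r$, let $Z'\subset T^*X'\times B'$ be the universal spectral cover, cut out by the Cayley–Hamilton equations. It is finite over $X'\times B'$, but in general it is not flat. Recall that the crystalline differential operators form an Azumaya algebra $\mathcal D$ of rank $p^{2d}$ on $T^*X'$ [BMR].

**Theorem B.** *Fix $r$. For all sufficiently large $p$ and every geometric fibre $X$ of characteristic $p$, the algebra $\mathcal D$ has a splitting module $\mathcal L$ on $Z'_S$, for some étale surjection $S\to B'$. Thus $\mathcal N\mapsto\mathcal L\otimes\mathcal N$ is an equivalence from quasi-coherent Higgs sheaves on $Z'_S$ to quasi-coherent $\mathcal D|_{Z'_S}$-modules.*

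*One can choose $\mathcal L$ so that it induces an isomorphism as in Theorem A(2), and so that there are functorial isomorphisms*
$$F_*\big((\mathcal L\otimes\mathcal N)\otimes\Omega_X^\bullet,\nabla\big)\ \simeq\ \big(\mathcal N\otimes\Omega^\bullet_{X'},\phi\big)\qquad\text{in }D(X'\times S).$$
*In particular $H^*_{\rm dR}(X,E)\simeq H^*_{\rm Dol}(X',E')$ for all corresponding bundles of rank $r$.*

The bound $p_0$ is not explicit, although Theorem 3.3 gives a sufficient condition at a given prime. Neither of its two dependences can be removed.

**Proposition C.**

1. *For every $p$ there is a smooth projective $X$, liftable to $W(k)$, for which Theorem A fails with $G=\mathrm{GL}_1$.*
2. *There is a smooth projective surface in characteristic zero with the following property. For infinitely many $p$, some reduction modulo $p$ has a rank $r$ and a point of $B'$ whose Hitchin fibre is nonempty and whose $p$-Hitchin fibre is empty.*

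### The method

The obstruction to the correspondence is a gerbe. On a curve it is trivial because an $H^2$ vanishes. In higher dimension we argue in three steps.

First, we replace the regular centralizer of [Ng, CZ] by the group of all equivariant maps from the commuting scheme to $G$.

Second, over the formal neighbourhood of $0\in B'$ we lift the obstruction to mixed characteristic, where the exponential kills it after inverting $p$. Its infinitely many graded pieces are therefore torsion classes. They all lie in one finitely generated module, so they vanish simultaneously for almost all $p$.

Third, we algebraize, and use additivity of the $p$-curvature to pass from a neighbourhood of $0$ to all of $B'$.

The lift in §4 is modelled on the Hodge–Tate gerbe of Drinfeld and Bhatt–Lurie [Dr, BL]; see [Bh] for its role in the work of Bhatt and M. Zhang. We construct what we need directly. In low degrees the resulting cocycle is a variant of the exponential twisting of [OV, LSZ]. The third step is inspired by Heuer's $p$-adic Simpson correspondence [He].

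## 2. Cones and their centres

In this section $X$ is smooth and proper over a ring $\Lambda$, which is either a field or a finitely generated $\mathbb Z$-algebra. Let $\mathfrak C\to X$ be the scheme of elements $\theta\in\mathfrak g\otimes\Omega^1_X$ whose components commute, as in [CN]. In local coordinates we write $\theta=\sum\theta_j\,dx_j$.

**Definition 2.1.** A *cone* is a pair $(Y,B)$ as follows.

* $B$ is the spectrum of a finitely generated, nonnegatively graded $\Lambda$-algebra with degree zero part $\Lambda$. Its vertex is denoted $0$.
* $Y\subset\mathfrak C\times B$ is a $G$-stable closed subscheme containing the locus $\{\theta=0,\ b=0\}$. Its ideal is homogeneous, where the coordinates of $\theta$ have degree $1$.
* For every geometric point $(x,\theta,0)$ of $Y$, the closure of the $G$-orbit of $\theta$ contains $0$.

Cones are stable under base change. We use two examples. For both, assume that the modules $H^0(X,\mathrm{Sym}^{e_i}\Omega^1_X)$ are locally free and commute with base change, and let $B$ be the Hitchin base.

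*The Hitchin cone* is $Y=\{(\theta,b):c_i(\theta)=b_i\}$. The last condition of Definition 2.1 holds once finitely many primes, depending on $G$ and $d$, are inverted. Indeed, in characteristic zero a commuting tuple with all $c_i(\theta)=0$ spans an abelian algebra of nilpotent elements. It is therefore conjugate into the nilradical of a Borel subalgebra, and a cocharacter contracts it to $0$. By Chevalley's constructibility theorem, the same conjugacy statement holds in all large characteristics.

*The spectral cones* are cones for the group $\mathbb G_m$, for which $\mathfrak C=T^*X$. Take $B$ to be the Hitchin base of $\mathrm{GL}_r$. Let $Z\subset T^*X\times B$ be the zero scheme of the section $\theta^r-b_1\theta^{r-1}+\dots\pm b_r$ of $\mathrm{Sym}^r\Omega^1_X$. Let $\mathcal I$ be the product of the ideals of $Z$ and of the zero section. Then $Z_m=V(\mathcal I^m)$ is a cone for each $m\ge1$.

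**Lemma 2.2.** *For a cone $(Y,B)$ and a representation $V$ of $G$ on a finite projective $\Lambda$-module, the sheaf $(\mathcal O_Y\otimes V)^G$ is coherent on $X\times B$.*

*Proof.* Work locally on $X$. By Seshadri [Se, Theorems 2 and 3], the algebra $\mathcal O_Y^G$ is finitely generated, $(\mathcal O_Y\otimes V)^G$ is finite over it, and $Y\to\operatorname{Spec}\mathcal O_Y^G$ is surjective. A homogeneous invariant of positive degree vanishes at every geometric point of $Y$ over $0\in B$. It is therefore nilpotent modulo $\mathcal O(B)_{>0}\mathcal O_Y^G$. By the graded Nakayama lemma, $\mathcal O_Y^G$ is finite over $\mathcal O_{X\times B}$. ∎

For a scheme $T$ over $X\times B$, put
$$J(T)=\mathrm{Map}^G(Y_T,G),\qquad \mathfrak j(T)=\mathrm{Map}^G(Y_T,\mathfrak g),$$
where $G$ acts on the targets by conjugation. These are fppf sheaves, and they commute with filtered colimits of rings. The tautological element $\theta$ is a section of $\mathfrak j\otimes\Omega^1_X$.

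**Lemma 2.3.** *Let $y=(\theta,b)$ be a scheme-valued point of $Y_T$.*

1. *The values at $y$ of all sections of $J$ and $\mathfrak j$ commute with one another. In particular $J$ is commutative.*
2. *If the components of $\theta$ lie in the Lie algebra of a parabolic subgroup $P$, then these values lie in $P$ and $\operatorname{Lie}P$ respectively.*

*The same holds with $Y_T$ replaced by any $G$-stable closed subscheme.*

*Proof.* (1) Let $f\in J(T)$. By equivariance, $f(y)$ commutes with the scheme-theoretic stabilizer of $y$. Since the $\theta_j$ commute, this stabilizer contains the points $1+\epsilon\theta_j$ over the dual numbers. So $f(y)$ centralizes $\theta$, and hence itself lies in the stabilizer. This proves the claim for $J$. The claims involving $\mathfrak j$ follow from the inclusion $\mathfrak j(T)\subset J(T[\epsilon])$.

(2) Write $P$ as the attractor of a cocharacter $\lambda$. The map $t\mapsto\lambda(t)y$ extends to $t=0$ inside the closed subscheme $Y_T$. Hence so does $f(\lambda(t)y)=\lambda(t)f(y)\lambda(t)^{-1}$, which means that $f(y)\in P$. The argument for $\mathfrak j$ is the same. ∎

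A $T$-point of the stack $\mathcal Y=[Y/G]$ over $X\times B$ is a $G$-bundle $E$ on $T$ with a field $\phi\in\operatorname{ad}E\otimes\Omega^1_X$ satisfying the equations of $Y$. Sections $f\in J(T)$ and $z\in\mathfrak j(T)$ can be evaluated on it, giving $f(\phi)\in\operatorname{Aut}(E,\phi)$ and $z(\phi)\in\operatorname{ad}E$. In particular, points of $\mathcal Y$ can be twisted by $J$-torsors.

## 3. The local correspondence and its gerbe

Now let $X$ be over $k$, and let $(Y',B')$ be a cone for $X'$, with associated $J$, $\mathfrak j$ and $\mathcal Y$. For $T$ over $X'\times B'$, put
$$T^\flat=T\times_{X'}X,\qquad J^\flat(T)=J(T^\flat).$$
The derivations of $X$ act on $T^\flat$ linearly over $T$, and connections on $T^\flat$ are taken along $X$. Cartier descent identifies bundles on $T$ with flat bundles on $T^\flat$ of zero $p$-curvature.

Let $\mathcal Y^{\rm dR}(T)$ be the groupoid of flat $G$-bundles $(E,\nabla)$ on $T^\flat$ such that $(E,\psi)\in\mathcal Y(T^\flat)$. For the Hitchin cone and any $S\to B'$, the definitions give
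$$\mathcal Y(X'\times S)=\mathrm{Higgs}_G(X')(S),\qquad\mathcal Y^{\rm dR}(X'\times S)=\mathrm{Loc}_G(X)(S),\tag{3.1}$$
where $S$-points are taken over $B'$.

Put $\mathcal A=\mathfrak j\otimes_{\mathcal O_{X'}}F_*\Omega^1_{X,\rm cl}$. Let $\pi:X'\to X$ be the projection and $C$ the Cartier operator. Define an additive map
$$\Psi:\mathcal A\to\mathfrak j\otimes\Omega^1_{X'},\qquad\Psi(z\otimes\omega)=z^{[p]}\otimes\pi^*\omega-z\otimes C\omega .$$

This map computes $p$-curvatures. Let $\nabla$ be flat, and let $a=\sum z_i\omega_i$, where the $z_i$ are commuting horizontal sections of the adjoint bundle and the $\omega_i$ are closed. Then $\nabla+a$ is flat. Jacobson's formula gives
$$(\nabla_v+a_v)^p=\nabla_v^p+a_v^p+(\operatorname{ad}\nabla_v)^{p-1}a_v .$$
Cartier's formula says that $C\omega$ corresponds to the $p$-linear map $v\mapsto\omega(v^p)-v^{p-1}\omega(v)$. Together they give
$$\psi_{\nabla+a}=\psi_\nabla+\sum_i\big(z_i^{[p]}\otimes F^*\pi^*\omega_i-z_i\otimes F^*C\omega_i\big).\tag{3.2}$$
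In particular $\Psi$ is well defined: $\Psi(a)$ is the $p$-curvature of $d+a$ on the trivial bundle over $Y'_{T^\flat}$.

**Proposition 3.1.** *If $a\in\mathcal A(T)$ satisfies $\Psi(a)=\theta$, then*
$$\Phi_a(E',\phi)=\big(F^*E',\ \nabla^{\rm can}+a(\phi)\big)$$
*is an equivalence $\mathcal Y|_T\to\mathcal Y^{\rm dR}|_T$.*

*Proof.* By Lemma 2.3 and (3.2), this connection is flat with $p$-curvature $F^*\phi$.

Conversely, let $(E,\nabla)\in\mathcal Y^{\rm dR}(T)$. Since $\psi$ is horizontal, $\nabla$ identifies the two pullbacks of $(E,\psi)$ to the first neighbourhood of the diagonal of $T^\flat/T$. Evaluation is natural, so $z(\psi)$ is horizontal for every $z\in\mathfrak j(T)$.

By (3.2), $\nabla-a(\psi)$ is then flat with zero $p$-curvature. By Lemma 2.3, $\psi$ is still horizontal for it. So $(E,\psi)$ descends to a point of $\mathcal Y(T)$. The two constructions are mutually inverse. ∎

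Since $J$ is commutative, $\operatorname{dlog}g=g^{-1}dg$ defines a homomorphism $J^\flat\to\mathcal A$. We have $\Psi\circ\operatorname{dlog}=0$, because $d+\operatorname{dlog}g$ is gauge equivalent to $d$.

For a scalar $t$, or a function $t$ on the base, let $\mathscr G_t$ be the fppf quotient stack
$$\mathscr G_t=\big[\{a\in\mathcal A:\Psi(a)=t\theta\}\,/\,J^\flat\big].$$
An object is given on a cover by forms $a_\alpha$ and a $J^\flat$-valued cocycle $g_{\alpha\beta}$ with
$$\Psi(a_\alpha)=t\theta,\qquad a_\beta-a_\alpha=\operatorname{dlog}g_{\alpha\beta}.\tag{3.3}$$
Adding forms and multiplying cocycles gives a product $\mathscr G_t\times\mathscr G_{t'}\to\mathscr G_{t+t'}$.

**Lemma 3.2.** *Any two objects of $\mathscr G_1$ are locally isomorphic, and their automorphism sheaf is $J$.*

*Proof.* The kernel of $\operatorname{dlog}$ is $J$, because functions killed by $d$ descend along Frobenius.

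Suppose $\Psi(a)=0$. By Cartier descent, the trivial bundle with connection $d+a$ is the pullback of a $G$-equivariant $G$-bundle on $Y'_T$. After the fppf base change $T^\flat\to T$, we may assume that $T^\flat\to T$ has a section. Restriction along this section trivializes the descended bundle equivariantly. So $d+a$ is equivariantly gauge equivalent to $d$, that is, $a\in\operatorname{dlog}J^\flat(T)$. ∎

For $S\to B'$, define
$$\mathscr P(S)=\{\text{fppf }J\text{-torsors on }X'\times S\},\qquad\mathscr H(S)=\mathscr G_1(X'\times S).$$
By Lemma 3.2, $\mathscr H$ is a pseudo-torsor under $\mathscr P$.

A section $g$ of $J^\flat$ gives an isomorphism $g(\phi):\Phi_{a+\operatorname{dlog}g}\to\Phi_a$. By descent, every $\xi\in\mathscr H(S)$ therefore gives an equivalence
$$\Phi_\xi:\mathcal Y|_{X'\times S}\xrightarrow{\ \sim\ }\mathcal Y^{\rm dR}|_{X'\times S}.\tag{3.4}$$
The bundle underlying $\Phi_\xi(E',\phi)$ is the twist of $F^*E'$ by the $J^\flat$-torsor underlying $\xi$.

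Call $\xi$ *algebraically trivial* if the following holds at each geometric point $s$ of $S$. There are a smooth connected variety $\Gamma$ over $s$ and a $J^\flat$-torsor on $X'\times\Gamma$, one of whose fibres is trivial and another of which underlies $\xi_s$.

The main work is to prove the following existence theorem.

**Theorem 3.3.** *Let $A$ be a smooth $\mathbb Z$-algebra, $\mathcal X$ a smooth proper $A$-scheme, $(Y,B)$ a cone for $\mathcal X$, and $p$ a prime. Assume:*

* *(i) for some closed embedding $G\subset\mathrm{GL}_\nu$, there is a $G$-stable decomposition $\mathfrak{gl}_{\nu,A}=\mathfrak g_A\oplus\mathfrak m$;*
* *(ii) $\mathcal O_Y$ has no $p$-torsion;*
* *(iii) $H^2\big(\mathcal X,(\mathcal O_Y\otimes\mathfrak g)^G\big)$ has no $p$-torsion.*

*Let $A\to k$ be a geometric point of characteristic $p$, and put $X=\mathcal X_k$. Let $(Y',B')$ be the cone for $X'$ obtained by base change along $A\to k\xrightarrow{\rm Frob}k$. Then $\mathscr H$ has an algebraically trivial section over some étale cover of $B'$.*

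## 4. The formal solution

Keep the hypotheses of Theorem 3.3. As sheaves on $\mathcal X$, write $\mathcal O_Y=\bigoplus_{n\ge0}\mathcal O_n$ and $\mathfrak j_n=(\mathcal O_n\otimes\mathfrak g)^G$. In this section we solve (3.3), with $t=1$, in power series with respect to the degree $n$.

### 4.1. Notation

Choose a Frobenius lift on the $p$-adic completion $\hat A$. Cover $\mathcal X$ by finitely many affine opens $U_\alpha$ with étale coordinates $x_1,\dots,x_d$. Let $\varphi_\alpha$ be the Frobenius lift on the $p$-adic completion of $U_\alpha$ that extends the lift on $\hat A$ and sends $x_j$ to $x_j^p$.

When working on an intersection $U$ of these opens, we write $R$ for the $p$-adic completion of $\mathcal O(U)$, and $\Omega=\Omega^1_{U/A}\otimes R$. The ring $R$ is flat over $\mathcal O(U)$.

For an $R$-algebra $Q$, let $\mathcal J(Q)$ be the group of $G$-equivariant elements of
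$$G\Big(\prod_{n\ge0}\mathcal O_n(U)\otimes_{\mathcal O(U)}Q\Big)$$
with constant term $1$. It is commutative, by Lemma 2.3 applied to the truncations of $Y$. If $Q$ is flat over $R$, then (ii) shows that $\mathcal J(Q)$ is the subgroup of $\mathcal J(Q[1/p])$ consisting of matrices with integral entries.

By (i), the map $G\times\mathfrak m\to\mathfrak{gl}_\nu$, $(g,m)\mapsto g(1+m)$, is étale at $(1,0)$. Its formal inverse, followed by the first projection, is a retraction $\rho:\widehat{\mathrm{GL}}_\nu\to\widehat G$ of formal completions at $1$. It commutes with conjugation by $G$ and satisfies
$$\rho(gh)=g\,\rho(h)\qquad(g\in\widehat G).\tag{4.1}$$

We write $W$ for the $p$-typical Witt vectors, $w_n$ for the ghost components, and $\mathsf F,\mathsf V$ for Frobenius and Verschiebung. The morphism $\mathsf F:W\to W$ is faithfully flat. Indeed, $\mathsf F:W_{n+1}\to W_n$ is a map of smooth $\mathbb Z$-schemes. Over $\mathbb Z[1/p]$ it is a projection in ghost coordinates, and over $\mathbb F_p$ it is a projection followed by Frobenius.

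### 4.2. Integral models of the tangent bundle

Work on $U\subset U_\alpha\cap U_\beta$. Let $R_2=R\hat\otimes_{\hat A}R$, let $\mu:R_2\to R$ be multiplication, and let $I=\ker\mu$. Then $I/I^2=\Omega$.

The Frobenius lift $\varphi_\alpha\otimes\varphi_\beta$ gives a ring map $s:R_2\to W(R_2)$ with $w_n\circ s=(\varphi_\alpha\otimes\varphi_\beta)^n$. Put $\bar s=W(\mu)\circ s$. For $u\in I$, write $\bar s(u)=\mathsf Vy(u)$ with $y(u)\in W(R)$.

Define $D(u)=D_{\alpha\beta}(u)\in W(\mathrm{Sym}_R\Omega\,[1/p])$ by
$$w_0(D(u))=(u\bmod I^2),\qquad\mathsf FD(u)=y(u).$$
Ghost components show that $D$ is additive and that
$$D(cu)=\bar s(c)D(u)\qquad(c\in R_2).\tag{4.2}$$
For $a\in R$, abbreviate $D(a\otimes1-1\otimes a)$ to $D(a)$, and likewise for other functions on $I$. The ghost components of $D(a)$ are
$$\Big(da,\ \frac{\varphi_\alpha a-\varphi_\beta a}{p},\ \frac{\varphi_\alpha^2a-\varphi_\beta^2a}{p},\ \dots\Big).\tag{4.3}$$

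Let $Q_{\alpha\beta}\subset\mathrm{Sym}_R\Omega\,[1/p]$ be the $R$-algebra generated by the Witt components of all the $D(u)$.

**Lemma 4.1.** *For any étale coordinates $x_j$ on $U$, the algebra $Q_{\alpha\beta}$ is generated by the components of the $D(x_j)$, subject only to the relations $\mathsf FD(x_j)=y(x_j)$. It is faithfully flat over $R$.*

*Proof.* The elements $u_j=x_j\otimes1-1\otimes x_j$ generate $I/I^2$. By Nakayama's lemma there is $c\in1+I$ with $cI\subset(u_1,\dots,u_d)$. The Witt vector $\bar s(c)$ has zeroth component $1$, so it is a unit because $R$ is $p$-adically complete. By (4.2), every $D(u)$ is a $W(R)$-linear combination of the $D(x_j)$.

So the algebra with the stated presentation surjects onto $Q_{\alpha\beta}$. That algebra is faithfully flat over $R$, being a base change of $\mathsf F:W^d\to W^d$. In particular it has no $p$-torsion. After inverting $p$ it is the polynomial ring on the $w_0(D(x_j))=dx_j$. The surjection is therefore injective. ∎

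Let $\Delta$ be the comultiplication of $\mathrm{Sym}_R\Omega$, given by $\Delta(da)=da\otimes1+1\otimes da$. On triple intersections, (4.3) gives the identity of Witt vectors
$$\Delta D_{\alpha\gamma}(a)=D_{\alpha\beta}(a)\otimes1+1\otimes D_{\beta\gamma}(a).\tag{4.4}$$
So $\Delta$ maps $Q_{\alpha\gamma}$ to $Q_{\alpha\beta}\otimes_RQ_{\beta\gamma}$.

### 4.3. The obstruction is torsion

Regard $\theta=\sum\theta_j\,dx_j$ as an element of $\mathfrak j_1\otimes\mathrm{Sym}_R\Omega$. Then $\exp\theta\in\mathcal J(\mathrm{Sym}_R\Omega\,[1/p])$, and
$$\Delta\exp\theta=(\exp\theta\otimes1)(1\otimes\exp\theta).$$

**Proposition 4.2.** *There is a Čech cocycle $\kappa_{\alpha\beta}\in\mathcal J(R[1/p])$, on the opens $U_\alpha\cap U_\beta$, such that*
$$v_{\alpha\beta}:=\exp(\theta)\,\kappa_{\alpha\beta}\ \in\ \mathcal J(Q_{\alpha\beta}).$$
*Consequently $v_{\alpha\alpha}=\exp\theta$ and $\Delta v_{\alpha\gamma}=(v_{\alpha\beta}\otimes1)(1\otimes v_{\beta\gamma})$.*

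*Proof.* We first construct a cochain with the integrality property. Let $\mathrm{AH}(x)=\exp\big(\sum_n x^{p^n}/p^n\big)\in\mathbb Z_{(p)}[[x]]$ be the Artin–Hasse series. Taking matrix powers in $\mathfrak{gl}_\nu$, we have
$$\prod_{j}\prod_{m\ge0}\mathrm{AH}\big(\theta_j^{p^m}D(x_j)_m\big)=\exp\Big(\sum_{j}\sum_{n\ge0}\frac{\theta_j^{p^n}\,w_n(D(x_j))}{p^n}\Big)=\exp(\theta)\,\kappa^0_{\alpha\beta}.\tag{4.5}$$
Here $\kappa^0_{\alpha\beta}$ collects the terms with $n\geq1$, so it is an equivariant matrix with coefficients in $R[1/p]$. The left side has coefficients in $Q_{\alpha\beta}$. Applying $\rho$ and using (4.1), we see that $\kappa_{\alpha\beta}=\rho(\kappa^0_{\alpha\beta})$ has the integrality property.

The coboundary of this cochain is
$$(\partial\kappa)_{\alpha\beta\gamma}=\kappa_{\alpha\beta}\kappa_{\beta\gamma}\kappa_{\alpha\gamma}^{-1}=(v_{\alpha\beta}\otimes1)(1\otimes v_{\beta\gamma})(\Delta v_{\alpha\gamma})^{-1}.$$
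It has coefficients both in $R[1/p]$ and in $Q=Q_{\alpha\beta}\otimes_R Q_{\beta\gamma}$. For $M=\mathcal O_n(U)\otimes R$, the map $M[1/p]/M\to(M[1/p]/M)\otimes_RQ$ is injective, because $Q$ is faithfully flat. Hence $\partial\kappa$ takes values in $\mathcal J(R)$.

Multiplying $\kappa$ by a cochain with values in $\mathcal J(R)$ preserves the integrality property. We use this freedom to kill $\partial\kappa$ one degree at a time.

Suppose $\partial\kappa=1+o_n+(\text{terms of degree}>n)$. Then $o_n$ is a Čech $2$-cocycle of $\mathfrak j_n$ on the $p$-adic completion of $\mathcal X$. By the theorem on formal functions, its class lies in $H^2(\mathcal X,\mathfrak j_n)\otimes_A\hat A$. This group has no $p$-torsion, by (iii).

On the other hand, $\log\kappa$ is a cochain with values in $\prod_m\mathfrak j_m\otimes R[1/p]$. Since $\mathcal J$ is commutative,
$$o_n=\partial\big((\log\kappa)_n\big).$$
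So the class of $o_n$ is killed by a power of $p$, and is therefore zero.

Write $o_n=\partial b$, where $b$ is an integral cochain of $\mathfrak j_n$. The cochain $\rho(1+b)$ takes values in $\mathcal J(R)$ and equals $1+b$ modulo degree $>n$. Replacing $\kappa$ by $\kappa\,\rho(1+b)^{-1}$ removes $o_n$. These corrections converge degree by degree to a cocycle. ∎

### 4.4. Reduction modulo $p$

We now extract a solution of (3.3) from the $v_{\alpha\beta}$.

Let $N$ be an $\mathbb F_p$-algebra with a square-zero ideal $\mathfrak a$. Let $i_1,i_2:R\to N$ be ring maps that agree on $\hat A$ and are congruent modulo $\mathfrak a$. Then $f(a)=i_1(a)^p=i_2(a)^p$ is a ring map, and we regard $N$ as an $R$-algebra *through $f$*.

Put $\sigma=W(i_1\otimes i_2)\circ s:R_2\to W(N)$. On $W(N)$ the operator $\mathsf F$ is induced by the Frobenius of $N$, so $\mathsf F\sigma=W(f)\,\bar s$. For $u\in I$, write
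$$\sigma(u)=[\epsilon(u)]+\mathsf Vz(u),\qquad\epsilon(u)\in\mathfrak a.\tag{4.6}$$
On $\mathfrak a$ the Teichmüller map is additive. Also $\mathsf F[\epsilon]=0$ and $c\,[\epsilon]=[c_0\epsilon]$ for $c\in W(N)$ and $\epsilon\in\mathfrak a$. It follows that $z$ is additive and that
$$z(cu)=W(f)(\bar s(c))\,z(u).$$
Applying $\mathsf F$ to (4.6) gives $\mathsf VW(f)y(u)=pz(u)=\mathsf{VF}z(u)$. Thus $\mathsf Fz(u)=W(f)y(u)$.

By Lemma 4.1 there is an $R$-algebra map $Q_{\alpha\beta}\to N$ sending $D(x_j)$ to $z(x_j)$. By (4.2) and the corresponding property of $z$, it sends $D(u)$ to $z(u)$ for every $u\in I$. Let
$$g_{\alpha\beta}(i_1,i_2)\in\mathcal J(N)$$
be the image of $v_{\alpha\beta}$.

Let $s_\alpha:R\to W(R)$ be the ring map attached to $\varphi_\alpha$. Then
$$\sigma(a\otimes1-1\otimes a)=W(i_1)s_\alpha(a)-W(i_2)s_\beta(a).$$
These differences telescope. So (4.4) and Proposition 4.2 give
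$$g_{\alpha\beta}(i_1,i_2)\,g_{\beta\gamma}(i_2,i_3)=g_{\alpha\gamma}(i_1,i_3)\tag{4.7}$$
for any three such maps.

First take $N=\mathcal O(U_k)$ with the natural map $i:R\to N$. Here $f$ corresponds to $X\xrightarrow{F}X'\to\mathcal X$. So $g_{\alpha\beta}:=g_{\alpha\beta}(i,i)$ is a cocycle of equivariant formal maps from $Y'\times_{X'}X$ to $G$.

Next take $N=\mathcal O(U_k)\oplus\Omega^1_{U_k}$, with the two maps $i$ and $i'=i+d\circ i$. By functoriality, $g_{\alpha\beta}(i',i')=g_{\alpha\beta}+dg_{\alpha\beta}$. Define $a_\alpha$ by $g_{\alpha\alpha}(i',i)=1-a_\alpha$. Computing $g_{\alpha\beta}(i',i)$ in two ways by (4.7) gives
$$(g_{\alpha\beta}+dg_{\alpha\beta})(1-a_\beta)=(1-a_\alpha)\,g_{\alpha\beta}.$$
That is, $a_\beta-a_\alpha=\operatorname{dlog}g_{\alpha\beta}$.

It remains to compute $a_\alpha$. For the coordinates of $U_\alpha$ we have $s_\alpha(x_j)=[x_j]$. In $W(\mathbb Z[x,\epsilon]/\epsilon^2)$, ghost components show that
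$$[x+\epsilon]-[x]=(\epsilon,\ x^{p-1}\epsilon,\ x^{p^2-1}\epsilon,\ \dots).$$
So $z(x_j)_m=x_j^{p^{m+1}-1}dx_j$. For $\beta=\alpha$ we have $\kappa^0_{\alpha\alpha}=1$, so the left side of (4.5) is $\exp\theta=v_{\alpha\alpha}$. Therefore
$$a_\alpha=-\sum_j\sum_{m\ge0}\theta_j^{[p^m]}\,x_j^{p^{m+1}-1}dx_j .$$
This form is closed. With $x_j'=\pi^*x_j$, its $p$-curvature is the telescoping sum
$$\Psi(a_\alpha)=-\sum_{j,m}\Big(\theta_j^{[p^{m+1}]}(x_j')^{p^{m+1}-1}-\theta_j^{[p^m]}(x_j')^{p^m-1}\Big)dx_j'=\theta .$$

We have proved:

**Proposition 4.3.** *The equations (3.3) with $t=1$ have a solution $(a_\alpha,g_{\alpha\beta})$ on a Zariski cover of $X'$, after completion with respect to the degree.* ∎

## 5. Proof of Theorem 3.3

**Step 1: algebraization.** Let $T=X'\times\operatorname{Spec}\widehat{\mathcal O}_{B',0}$. The quotient $\mathrm{GL}_\nu/G$ over $k$ is affine [Ri]. So $G$ is the scheme-theoretic stabilizer of a vector $v_0$ in some representation $V$ of $\mathrm{GL}_\nu$. Consider the sheaves on $T$
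$$\mathcal E=(\mathcal O_{Y'_{T^\flat}}\otimes\mathfrak{gl}_\nu)^G,\qquad\mathcal V=(\mathcal O_{Y'_{T^\flat}}\otimes V)^G.$$
They are coherent by Lemma 2.2. The first is an associative algebra, and $\mathcal E^\times$ acts linearly on $\mathcal V$. Invariants commute with flat base change. So on flat $T$-schemes, $J^\flat$ is the stabilizer of $v_0$ in $\mathcal E^\times$.

For a finite graded module over $\mathcal O_{X'}\otimes\mathcal O(B')$, completion with respect to the degree equals completion along $0\in B'$. Hence Proposition 4.3 defines the following data on the formal completion of $T$ along its closed fibre:

* a locally free right $\mathcal E$-module $M$ of rank one, with local bases related by $e_\beta=e_\alpha g_{\alpha\beta}$;
* a connection on $M$, given by $\nabla e_\alpha=e_\alpha a_\alpha$;
* a section $\tau$ of the twist of $\mathcal V$ by $M$, equal to $v_0$ in each basis $e_\alpha$.

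The connection is $\mathcal O_T$-linear. So Grothendieck's existence theorem algebraizes $M$, its module structure and $\nabla$. Lifting bases from the closed fibre shows that $M$ is locally free of rank one near that fibre, hence everywhere by properness. The twist of $\mathcal V$ by $M$ is then a coherent sheaf on $T$, and $\tau$ algebraizes as well.

Call a local basis of $M$ *adapted* if $\tau$ equals $v_0$ in that basis. Two adapted bases differ by a section of $J^\flat$. At each closed point of $T$, some $e_\alpha$ gives an adapted basis over the completed local ring. Since $T$ is excellent, this completion is a filtered colimit of smooth algebras over the local ring [Po]. So an adapted basis $e$ exists on a smooth neighbourhood of the point, and hence on an étale one.

Write $\nabla e=e\,a_e$. Over the completed local ring we have $e=e_\alpha g$ with $g\in J^\flat$, so $a_e=a_\alpha+\operatorname{dlog}g$. By faithful flatness, $a_e\in\mathcal A$ and $\Psi(a_e)=\theta$ after shrinking the neighbourhood. These neighbourhoods cover $T$. The $a_e$ and the transition functions between adapted bases define an object of $\mathscr G_1(T)$.

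**Step 2: approximation.** This object is given by finitely many sections of $\mathcal A$ and $J^\flat$, on an affine étale cover and its overlaps. It is therefore defined over a finitely generated $\mathcal O(B')$-subalgebra of $\widehat{\mathcal O}_{B',0}$. Artin approximation [Ar] gives an étale neighbourhood $(S_0,s_0)\to(B',0)$ and an object $\xi_0\in\mathscr H(S_0)$.

**Step 3: from a neighbourhood of $0$ to all of $B'$.** The grading defines an action $(t,b)\mapsto t\cdot b$ of the multiplicative monoid $\mathbb A^1$ on $B'$. It also defines equivariant maps
$$m_t:Y'_b\to Y'_{t\cdot b},\qquad\theta\mapsto t\theta .$$
Pullback by $m_t$ takes an object of $\mathscr G_1$ over $t\cdot b$ to an object of $\mathscr G_t$ over $b$.

In particular, $m_0^*(\xi_0|_{s_0})$ is an object of $\mathscr G_0$ over all of $X'\times B'$. Divide $\xi_0$ by it. Since $m_0\circ m_0=m_0$, we may then assume that $m_0^*(\xi_0|_{s_0})$ is trivial.

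Let $\widetilde S$ be the fibre product of $S_0\to B'$ with the action map $\mathbb A^1\times B'\to B'$. It is étale over $\mathbb A^1\times B'$. So it is a smooth curve over the factor $B'$, and it has the section $b\mapsto(s_0,0,b)$. Let $\Gamma\subset\widetilde S$ be the union of the connected components of the fibres that meet this section. It is open, by EGA IV, 15.6.5.

Pulling back $\xi_0$ gives an object $\eta$ of $\mathscr G_t$ on $X'\times\Gamma$, where $t:\Gamma\to\mathbb A^1$ is the projection. It is trivial along the section. Put
$$S_1=\{(\gamma_1,\gamma_2)\in\Gamma\times_{B'}\Gamma:\ t(\gamma_1)+t(\gamma_2)=1\}.$$
This scheme is étale over $\mathbb A^1\times B'$, hence smooth over $B'$. It surjects onto $B'$, because $t(\Gamma_b)$ is a nonempty open subset of $\mathbb A^1$ for every geometric point $b$.

The product $\eta_{\gamma_1}\eta_{\gamma_2}$ is an object of $\mathscr H(S_1)$. It is algebraically trivial, as the same product over the smooth connected variety $\Gamma_b\times\Gamma_b$ shows. Finally, a smooth surjection has sections étale locally. This proves Theorem 3.3. ∎

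## 6. Proof of Theorem A

**The hypotheses of Theorem 3.3 hold for almost all $p$.** By noetherian induction, we may assume that $\mathcal M$ is integral, and it suffices to prove the theorem over a nonempty open subset. If $\mathcal M$ lies over a single prime, we exclude that prime. Otherwise we shrink to $\mathcal M=\operatorname{Spec}A$, with $A$ smooth over $\mathbb Z$, so that the Hitchin cone is defined and commutes with base change.

Condition (i) holds over $\mathbb Q$, hence after inverting an integer. By Lemma 2.2 and properness, the module in (iii) is finitely generated over the noetherian ring $\mathcal O(B)$. Its $\mathbb Z$-torsion submodule is then finitely generated too, so it is killed by a single nonzero integer. The same argument applies to the torsion ideal of $\mathcal O_Y$.

So Theorem 3.3 applies at all but finitely many primes. It gives an étale cover $S\to B'$ and an algebraically trivial $\xi\in\mathscr H(S)$.

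**Part (1).** The pseudo-torsor $\mathscr H$ is thus an étale locally trivial torsor. By (3.1) and (3.4), we have a morphism $\mathscr H\times_{B'}\mathrm{Higgs}_G(X')\to\mathrm{Loc}_G(X)$. A section $f$ of $J$ acts on $\Phi_a(E',\phi)$ by $F^*(f(\phi))$, whether we regard it as an automorphism of $a$ or of $(E',\phi)$. So the morphism factors through the contracted product. Over $S$ the resulting morphism is $\Phi_\xi$, which is an isomorphism.

**Part (2).** We use $\Phi_\xi$. Let $(E,\nabla)=\Phi_\xi(E',\phi)$ at a geometric point of $S$. Algebraic triviality provides a family of $J^\flat$-torsors over a smooth connected variety $\Gamma$. Twisting $F^*E'$ by it gives a family of $G$-bundles containing both $F^*E'$ and $E$.

Let $U\subset X$ be open with complement of codimension at least $2$, and let $P\subset G$ be parabolic. We claim that $\phi$-invariant $P$-reductions of $E'|_{U'}$ correspond bijectively to $\nabla$-invariant $P$-reductions of $E|_U$.

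Let $E'_P$ be $\phi$-invariant. By Lemma 2.3(2), each $a_\alpha(\phi)$ and $g_{\alpha\beta}(\phi)$ preserves $F^*E'_P$. So $F^*E'_P$ twists to a $\nabla$-invariant reduction $E_P$.

Conversely, let $E_P$ be $\nabla$-invariant. Then it is $\psi$-invariant, so by the same lemma it is preserved by $\nabla-a_\alpha(\psi)$. It therefore descends locally to a $\phi$-invariant reduction of $E'$. These local reductions agree, because the $g_{\alpha\beta}(\phi)$ preserve their pullbacks. This proves the claim.

Let $\chi$ be a character of $P$. Twisting $F^*E'_P$ by the family over $\Gamma$ gives a line bundle on $U\times\Gamma$ having $F^*E'_P(\chi)$ and $E_P(\chi)$ as fibres. It extends to the smooth variety $X\times\Gamma$, and the degree of its fibres is constant. Hence
$$\deg E_P(\chi)=\deg F^*E'_P(\chi)=p\,\deg E'_P(\chi).$$
Slope stability and semistability are defined by the signs of these degrees, so both are preserved. ∎

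## 7. Proof of Theorem B

As in §6, we may work over a smooth $\mathbb Z$-algebra $A$ and shrink it freely.

**Choice of a thickening.** On $T^*\mathcal X\times B$, let $\mathcal O_0$ now denote the structure sheaf of the zero section, and let $K$ be its Koszul resolution. Let $\mathcal I$ be the ideal from §2. By the Artin–Rees lemma, there are integers $1=m_0<m_1<\dots<m_{2d}=m$ with the following property:

$(*)$ each map $K/\mathcal I^{m_{j+1}}K\to K/\mathcal I^{m_j}K$ is zero on cohomology sheaves in negative degrees.

By generic flatness, we may assume that these finitely many complexes have $A$-flat terms and $A$-flat cohomology. Then $(*)$ persists on every geometric fibre, and after étale base change on $B'$.

**The splitting.** Apply Theorem 3.3 to the group $\mathbb G_m$ and the cone $Z_m$. Its hypotheses hold for almost all $p$, as in §6. We obtain a line bundle $\mathcal L$ on $Z'_{m,S}\times_{X'}X$ with a flat connection of $p$-curvature $\theta$. This is a $\mathcal D$-module that is locally free of rank $p^d$ on $Z'_{m,S}$, so it is a splitting module. Morita theory gives the stated equivalence.

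The restriction of $\mathcal L$ to the zero section has zero $p$-curvature. It is therefore the Frobenius pullback of a line bundle on $X'\times S$. After dividing by that line bundle, we may assume that the restriction is $(\mathcal O_{X\times S},d)$. Algebraic triviality is preserved, since we can divide the deforming families by their restrictions to the zero section too.

By Cayley–Hamilton, functions on $Z'_m$ can be evaluated at the tautological commuting matrices on the Hitchin cone of $\mathrm{GL}_r$. This evaluation carries solutions of (3.3) to solutions of (3.3), and it preserves algebraic triviality. So on bundles of rank $r$, the functor $\mathcal L\otimes-$ is $\Phi_\xi$ for an algebraically trivial $\xi$. The proof of Theorem A(2) applies to it.

**Cohomology.** Put $\mathbb T=T^*X'\times S$. Let $\mathrm{Sp}=\mathcal D\otimes_{\mathcal O_X}\bigwedge^\bullet T_X$ be the Spencer resolution of $\mathcal O_{X\times S}$, regarded as a complex on $\mathbb T$. Set
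$$K_j=K/\mathcal I^{m_j}K,\qquad L_j=\mathcal Hom_{\mathcal D}(\mathcal L,\ \mathrm{Sp}/\mathcal I^{m_j}\mathrm{Sp}).$$
Both are complexes of vector bundles on $V(\mathcal I^{m_j})$ in degrees $[-d,0]$, with $\mathcal H^0=\mathcal O_0$.

For $\mathcal N$ on $Z'_S$, the Dolbeault complex of $\mathcal N$ is $\mathcal Hom(K_0,\mathcal N)$. By Morita equivalence, the de Rham complex of $\mathcal L\otimes\mathcal N$ is $\mathcal Hom(L_0,\mathcal N)$. It therefore suffices to show that $K_0\simeq L_0$ in the derived category of $V(\mathcal I)$.

On an affine open of $\mathbb T$, the projective module $\mathcal L$ lifts to a splitting module over the $\mathcal I$-adic completion. The Morita transform of the completed Spencer complex is then a projective resolution of $\mathcal O_0$. So it is homotopy equivalent to the completed Koszul complex. Thus the systems $(L_j)$ and $(K_j)$ are locally homotopy equivalent, compatibly with their maps to $\mathcal O_0$. In particular, $(L_j)$ also satisfies $(*)$.

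The complexes $\tau_{<0}L_j$ have cohomology in $d$ consecutive degrees, and the transition maps vanish on cohomology. So any composite of $d$ transition maps between them is zero in $D(\mathbb T)$. This has two consequences.

* The map $L_{2d}\to L_d$ factors through a map $\mathcal O_0\to L_d$ that induces the identity on $\mathcal H^0$.
* On any open subset, two maps $\mathcal O_0\to L_d$ inducing the identity on $\mathcal H^0$ have the same composite to $L_0$. Indeed, their difference factors through $\tau_{<0}L_d$.

Let $\sigma:\mathcal O_0\to L_0$ be the composite obtained from the first statement. By the second, $\sigma$ corresponds locally to the canonical map $\mathcal O_0\simeq K\to K_0$.

Let $\iota:V(\mathcal I)\to\mathbb T$ be the inclusion. The adjoint of $\sigma$ is a map $K_0=L\iota^*\mathcal O_0\to L_0$. It corresponds locally to the identity of $K_0$, so it is an isomorphism. ∎

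## 8. Proof of Proposition C

**(1)** Raynaud [Ra, Théorème 4.2.3] shows that every finite flat commutative group scheme over $W(k)$ is $\mathrm{Pic}^\tau$ of a smooth projective $W(k)$-scheme. Apply this to the $p$-torsion of a lift of a supersingular elliptic curve, and let $X$ be the special fibre.

Then $\mathrm{Pic}^0_X$ is infinitesimal and contains $\alpha_p$. Hence
$$H^0(X,d\mathcal O_X)\simeq H^1_{\rm fppf}(X,\alpha_p)\simeq\operatorname{Hom}(\alpha_p,\mathrm{Pic}_X)\neq0 .$$
So $C:H^0(X,\Omega^1_{\rm cl})\to B'=H^0(X',\Omega^1)$ has a nonzero kernel. For dimension reasons it is not surjective.

Consider a family of flat line bundles over a smooth variety $S$. Since $\mathrm{Pic}^0_X$ is infinitesimal, the underlying line bundle is locally constant on $S$. So the connection is locally $\nabla_0+\beta(s)$ with $\beta(s)$ closed. Its $p$-curvature is $\psi_0+\pi^*\beta-C\beta$. The term $\pi^*\beta$ has zero differential in $s$, so the differential of $S\to B'$ takes values in the image of $C$.

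Thus $\mathrm{Loc}_{\mathrm{GL}_1}(X)\to B'$ has no section over any nonempty étale $B'$-scheme. The Hitchin map, however, has the section $b\mapsto(\mathcal O,b)$. ∎

For (2) we need a refinement of the argument of [Zh].

**Lemma 8.1.** *Let $\Sigma$ be a smooth projective variety, and let $\eta\in H^0(\Sigma',\Omega^1)$ be non-closed. Then $t\eta$ is the $p$-curvature of a flat line bundle for only finitely many $t\in k$.*

*Proof.* These $t$ form a group killed by $p$. The Néron–Severi group is finitely generated, so the $t$ arising from line bundles in $\mathrm{Pic}^0$ form a subgroup of finite index. It suffices to show that this subgroup is finite.

Let $V_1$ and $V_2$ be the quotients of $H^0(\Sigma,\Omega^1_{\rm cl})$ and $H^0(\Sigma',\Omega^1)$ by the forms coming from the Albanese varieties. A line bundle in $\mathrm{Pic}^0$ has a flat connection pulled back from the Albanese variety. So the $p$-curvature of any flat connection on it, taken in $V_2$, lies in the image of $\pi^*-C:V_1\to V_2$.

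This map extends to a morphism of projective completions,
$$[\beta:u]\mapsto[\pi^*\beta-u^{p-1}C\beta:u^p].$$
Its image is closed, and its points at infinity are represented by closed forms. So the image does not contain the line $k\eta$, and it meets that line in a finite set. ∎

**(2)** We use a known example, due to Ekedahl, Shepherd-Barron and Taylor and to Langer; see [La1, La2]. There is a smooth compact quotient of the product of two upper half-planes such that, for infinitely many $p$, the cotangent bundle of a reduction modulo $p$ contains a big line bundle. Let $X$ be such a reduction, and let $L\subset\Omega^1_{X'}$ be big.

Choose $r$ prime to $p$ such that $|L^r|$ defines a birational map. Let $\omega$ be a rational generator of $L$. There is a nonzero section $f\omega^r$ of $L^r$ with
$$r\,d\omega+\operatorname{dlog}f\wedge\omega\neq0 .$$
Otherwise $d(f_1/f_2)\wedge\omega$ would vanish for all pairs of nonzero sections. That is impossible, because these ratios generate the function field.

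The section defines a finite flat cyclic cover of $X'$ of degree $r$ inside the total space of $L$. Its structure sheaf is a Higgs bundle $(E',\phi)$ of rank $r$. The eigenforms are $\zeta f^{1/r}\omega$ with $\zeta^r=1$, and they are generically distinct. Let $\Sigma'$ be a resolution of a component of the cover. The form $\eta=f^{1/r}\omega$ is regular on $\Sigma'$, and it is not closed, by the choice of $f$.

Suppose that a flat bundle lies over the same point of $B'$ as $(E',t\phi)$, with $t\ne0$. On a dense open subset of $\Sigma$, an eigenline of its $p$-curvature is a flat line bundle of $p$-curvature $t\eta$.

The obstruction to the existence of such a line bundle on all of $\Sigma$ is a class in $\mathrm{Br}(\Sigma')$ [OV, Proposition 4.2]. This group injects into the Brauer group of the function field, so the class vanishes. By Lemma 8.1, this happens for only finitely many $t$. For every other $t\neq0$, the Hitchin fibre through $(E',t\phi)$ is nonempty and the corresponding $p$-Hitchin fibre is empty. ∎
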